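# Local contraction and overconfidence of Dirichlet process posteriors in deconvolution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the posterior distribution of a Dirichlet process prior in mildly ill-posed deconvolution problems of integer degree $\beta$. These include Laplace deconvolution and the estimation of a monotone or $\beta$-monotone density. On intervals where the true mixing distribution has a density bounded away from zero and infinity, the posterior contracts in the supremum norm at the minimax rate, logarithmic factor included. This is polynomially faster than the rate given by the modulus of continuity. We then show that the posterior is overconfident: its spread is of smaller order than its distance to the truth. The average coverage of pointwise credible intervals tends to zero for every such truth, however smooth. The proof rests on an inequality for the spread of the posterior that holds for arbitrary priors. Our method also gives the pointwise rates of the nonparametric maximum likelihood estimator for every $\beta$.

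## 1. Introduction

In a statistical inverse problem the law of the data depends on the parameter $f$ through a smoothed version $Kf$. A prior on $f$ regularizes the inversion, and the posterior supplies an estimate together with error bars. One would like to know whether the estimate converges at the best possible rate, and whether the error bars can be trusted.

For Gaussian priors adapted to the operator, both questions can be answered by explicit computation [17, 18]. For other priors the general tool is the theorem of Knapik and Salomond [16], which inserts a contraction rate for $Kf$ into a modulus of continuity of the inverse of $K$. This tool has two limits. It bounds the distance to the truth from above, so it says nothing about coverage. It also allows the whole error in $Kf$ to sit near a single point, which is wasteful for local quantities.

Both limits matter for the Dirichlet process [8], the standard prior on an unknown mixing distribution $G$. Suppose that we sample from the density $p_G=k*G$. Nguyen [19] obtained contraction rates for $G$ in Wasserstein distances. For the Laplace kernel, Gao and van der Vaart [10] obtained $n^{-1/8}$ in the distance $W_1$, up to logarithms. Rousseau and Scricciolo [23] reached the optimal $n^{-1/5}$, again up to logarithms, with a Dirichlet mixture of normals as the prior on $G$. For monotone and $\beta$-monotone densities, nearly optimal global rates are given in [25, 28].

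Less is known locally. For a monotone density at an interior point, Jongbloed, van der Meulen and Pang [15] obtained $n^{-2/9}$ up to logarithms, while the optimal rate is $n^{-1/3}$. To our knowledge, neither the correct local rate nor the coverage of credible intervals has been determined for the Dirichlet process posterior in any of these models.

We answer both questions for a class of kernels whose $(\beta-1)$th derivative has a jump. Put
$$
b_n=\Bigl(\frac{\log n}{n}\Bigr)^{1/(2\beta+1)},\qquad s_n=b_n(\log n)^{-1/(4\beta)} .
$$
For the mixing distribution function, the posterior contracts locally uniformly at the minimax rate $b_n$. At most points its error really is of order $b_n$, but its spread is at most of order $s_n$. Credible intervals therefore miss the truth. Analogous statements hold for $p_G$ and its derivatives.

Failure of coverage is classical for Gaussian priors [7, 9], where it can be avoided by undersmoothing [17]. Logarithmic inflation of credible sets appears in the positive results of [24] for sieve priors, and projection posteriors for monotone functions can be conservative [6]. The failure found here involves no mismatch of smoothness. It occurs for every admissible base measure and every admissible truth.

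Several ideas in the proofs come from elsewhere. The leave-one-out computation behind Theorem 2.1 is related to Watanabe's identities between cross-validation and posterior variance [29]. The cut-off argument is modelled on interior estimates for finite element methods [20], and the choice of window on the doubling lemma of [21]. Moment matching for mixtures is taken from [12]. For supremum norm contraction by multiscale methods in direct problems, see [5].

Section 2 contains two results for arbitrary priors. Section 3 states the main theorems, and Section 4 treats shape constraints and maximum likelihood. The proofs are in Section 5, and Section 6 is a discussion.

We write $h^2(p,q)=\int(\sqrt p-\sqrt q)^2$. The empirical measure is $\mathbb P_n$, the log-likelihood is $\ell_n$, and $P_0$ and $\mathrm E_0$ refer to the true distribution. The letters $c,C$ denote positive constants, independent of $n$, that may change from line to line.

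## 2. General results

Let $X^n=(X_1,\dots,X_n)$ be a sample from a density $p_0$, and let $\Pi$ be any prior on densities. Fix a measurable set $\mathcal S$ of densities. Let $\langle\cdot\rangle_n$ denote expectation under the posterior conditioned on $\mathcal S$, defined as zero if $\int_{\mathcal S}e^{\ell_n}d\Pi=0$. Put $\bar p=\langle p\rangle_n$.

**Theorem 2.1.** *Suppose that $h(p,p_0)\le\epsilon$ for all $p\in\mathcal S$. Let $\phi_p(x)$ be jointly measurable with $|\phi_p|\le\tau$ for $p\in\mathcal S$. Then*
$$
\mathrm E_0\Bigl\langle\int\phi_p\,(p-\bar p)\Bigr\rangle_n\le \mathrm E_0^*\sup_{p\in\mathcal S}\bigl|(\mathbb P_{n+1}-P_0)\phi_p\bigr|+22\,\epsilon^2\tau .
$$

For $\phi_p=1_J(p-p_0)$, the left side is the expected posterior variance of $p(x)$, integrated over $J$. For $\phi_p=\varphi\int\varphi(p-p_0)$, it is the expected posterior variance of $\int\varphi p$.

The right side does not involve the prior. For a set of radius $\tau$ and effective dimension $D$, its first term is typically of order $\tau\sqrt{D/n}$. The spread is then of smaller order than $\tau$ as soon as $n\tau^2\gg D$. The Dirichlet process charges a multiple of $\log n$ for each atom, and we shall find $n\tau^2\asymp D\log n$.

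The second tool is a conditional form of the usual bound of the posterior by the prior mass and the marginal likelihood [11].

**Lemma 2.1.** *Let $\pi$ be a measurable function of the parameter, and let $Z$ be the conditional expectation of $e^{\ell_n}$ given $\pi$ under the prior. If $\Pi(B\mid\pi)\le a$ almost surely, then for every real $t$,*
$$
\Pi\bigl(B\cap\{\ell_n\le\log Z+t\}\mid X^n\bigr)\le ae^{t}.
$$

We shall take $\pi$ to be the normalized restriction of $G$ to the complement of an interval. The lemma then shows that no simple change inside the interval can greatly increase the likelihood of a posterior draw.

## 3. Deconvolution

### 3.1. Model and assumptions

We observe a sample from $p_0=k*G_0$. The known probability density $k$ satisfies the following conditions for an integer $\beta\ge1$.

**K1.** The restrictions of $k$ to $(-\infty,0)$ and $(0,\infty)$ extend to $C^\infty$ functions on the closed half-lines. The derivative $k^{(j)}$ has no jump at zero for $j<\beta-1$, and $k^{(\beta-1)}$ has one.

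**K2.** On each open half-line, $k$ is either identically zero or positive. For $|x|\ge1$ we have $k(x)\le Ce^{-c|x|}$ and $|k^{(j)}(x)|\le C_jk(x)$ for all $j$.

**K3.** The Fourier transform $\hat k$ has no real zeros, and at least one of the following holds:

- (A) $k$ is bounded away from zero on compact sets;
- (B) $1/\hat k$ is a polynomial.

Then $|\hat k(\xi)|\asymp|\xi|^{-\beta}$ at infinity, so the problem is mildly ill-posed of degree $\beta$. The Laplace density satisfies both (A) and (B), with $\beta=2$. Finite scale mixtures of Laplace densities satisfy (A). The density of a sum of $\beta$ independent exponential variables satisfies (B). If $\beta=1$, we assume, after a reflection if necessary, that the jump is upwards, and we take $k$ right-continuous.

Let $\mathcal G$ be the set of probability measures on a compact interval $\mathcal Z$. The prior $\Pi$ is the Dirichlet process with a fixed base measure $\alpha$ whose density on $\mathcal Z$ is bounded away from zero and infinity. We assume that $G_0$ is supported in the interior of $\mathcal Z$, and that on some open interval $U$ it has a density satisfying
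$$
c_0\le g_0\le 1/c_0 .
$$
No smoothness of $g_0$ is required, and $G_0$ is otherwise arbitrary. Throughout, $V$ is a compact subinterval of $U$.

A *target of order $d$* is one of the following functions $T_G$:

- the distribution function $F_G$ of $G$, with $d=1$;
- a derivative $p_G^{(j)}$, $0\le j\le\beta-1$, with $d=\beta-j$.

We use right-continuous versions and write $T_0=T_{G_0}$.

### 3.2. Contraction in the supremum norm

**Theorem 3.1.** *Let $T$ be a target of order $d$. If $k$ is an exponential density, assume that $T\ne F$. Then for some constant $M$,*
$$
\mathrm E_0\,\Pi\Bigl(\sup_{x\in V}|T_G(x)-T_0(x)|>Mb_n^d\Bigm|X^n\Bigr)\to0 .
$$
*Under (A), the posterior also contracts at the rate $b_n$ in $W_1$.*

The rate is optimal. No estimator attains $o(b_n^d)$ in this norm uniformly over the distributions that agree with $G_0$ outside $U$ and have a density in $[c_0/2,2/c_0]$ on $U$. This is shown at the end of Section 5.5.

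The Hellinger modulus of continuity of $T$ at $\delta$ is at least of order $\delta^{2d/(2\beta+1)}$, as one sees from a single bump. Evaluated at the direct rate $b_n^\beta$, it gives at best $n^{-4/25}$ for $F$ in Laplace deconvolution, and $n^{-2/9}$ for a monotone density. Theorem 3.1 gives $(\log n/n)^{1/5}$ and $(\log n/n)^{1/3}$.

**Remark 3.1.** Under (B), the proof for $T=p^{(j)}$ uses the compactness of $\mathcal Z$ only to establish consistency. The conclusion holds for any $G_0$ on $\mathbb R$ with a density as above on $U$, and any base measure with a density bounded below on $U$, provided the posterior is weakly consistent.

### 3.3. Credible intervals

Fix $\gamma\in(0,1)$. Let $C_n(x)$ be the interval between the posterior quantiles of $T_G(x)$ of levels $\gamma/2$ and $1-\gamma/2$. Let $C_n(x;\Lambda)$ be its dilation by a factor $\Lambda\ge1$ about its midpoint.

**Theorem 3.2.** *Let $T$ be any target of order $d$.*

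*(i) There is a constant $C$ such that, for every $\eta\in(0,1)$,*
$$
\limsup_n\ \mathrm E_0\int_V\Pi\bigl(|T_G(x)-T_0(x)|\le\eta b_n^d\mid X^n\bigr)\,dx\le C\eta^{1/\beta}.
$$

*(ii) If $G$ and $G'$ are independent draws from the posterior and $\lambda_n\to\infty$, then*
$$
\mathrm E_0\int_V\Pr\bigl(|T_G(x)-T_{G'}(x)|>\lambda_ns_n^d\mid X^n\bigr)\,dx\to0 .
$$

*(iii) If $\Lambda_n=o\bigl((\log n)^{d/(4\beta)}\bigr)$, then*
$$
\int_VP_0\bigl(T_0(x)\in C_n(x;\Lambda_n)\bigr)\,dx\to0 .
$$

Part (i) shows that the rate in Theorem 3.1, including its logarithm, is exact at most points and for each individual $G_0$. Part (iii) says that nominal 95% intervals, even multiplied by any fixed constant, eventually miss the truth on all but a vanishing fraction of $V$.

## 4. Shape constraints and maximum likelihood

A $\beta$-monotone density on $(0,\infty)$ is a scale mixture
$$
f(y)=\int\beta\,\theta^{-\beta}(\theta-y)_+^{\beta-1}\,dH(\theta).
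$$
The case $\beta=1$ gives the decreasing densities, and $\beta=2$ the convex decreasing ones. If $Y$ has density $f$, then $-\log Y$ has density $k*G$. Here $G$ is the law of $-\log\theta$, and $k$ is the density of a sum of independent exponential variables with rates $1,\dots,\beta$. Thus (B) holds, and a Dirichlet process on $H$ induces one on $G$.

Since $f(y)=p_G(-\log y)/y$, the derivative $f^{(j)}(y)$ is a combination of $p_G,\dots,p_G^{(j)}$ at $-\log y$, with nonvanishing leading coefficient. By Theorem 3.1 the lower derivatives have error $O(b_n^{\beta-j+1})=o(s_n^{\beta-j})$. This gives the following.

**Corollary 4.1.** *Suppose that the induced $G_0$ and base measure satisfy the assumptions of Section 3.1. Then Theorems 3.1 and 3.2 hold for $T=f^{(j)}$, $0\le j<\beta$, with $d=\beta-j$.*

The logarithm in the pointwise rate is caused by the prior, as the next theorem shows. Put $r_n=n^{-1/(2\beta+1)}$.

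**Theorem 4.1.** *Let $\hat G$ maximize the likelihood over $\mathcal G$, and let $x_0\in U$. Then*
$$
p_{\hat G}^{(j)}(x_0)-p_0^{(j)}(x_0)=O_P(r_n^{\beta-j}),\qquad 0\le j<\beta,
$$
*and the nearest support points of $\hat G$ on either side of $x_0$ are at distance $O_P(r_n)$. Under (A), also $F_{\hat G}(x_0)-F_0(x_0)=O_P(r_n)$.*

*Under (B), the first two assertions also hold for the maximizer over all distributions on $\mathbb R$, without restriction on the support of $G_0$, provided that it is weakly consistent.*

For $\beta$-monotone densities, consistency is proved in [2]. The pointwise rates are classical for $\beta=1$ [22] and $\beta=2$ [14]. For general $\beta$, Balabdaoui and Wellner [1] derived them, and the bound on the gaps between support points, from a conjecture on Hermite spline interpolation. Theorem 4.1 needs no such hypothesis.

## 5. Proofs

### 5.1. Proofs of Section 2

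*Proof of Theorem 2.1.* Subtracting $P_0\phi_p$ from $\phi_p$ changes neither the left side nor the supremum. So assume that $P_0\phi_p=0$ and $|\phi_p|\le2\tau$. By symmetry of the observations and Bayes' formula,
$$
\mathrm E_0\langle\mathbb P_{n+1}\phi_p\rangle_{n+1}
=\mathrm E_0\langle\phi_p(X_{n+1})\rangle_{n+1}
=\mathrm E_0\int_{\bar p>0}\frac{p_0}{\bar p}\,\langle\phi_p\,p\rangle_n .
$$
The first expression is at most the expected supremum in the theorem.

We may assume that $\int_{\mathcal S}e^{\ell_n}d\Pi>0$, since otherwise all brackets vanish. On $\{\bar p>0\}$,
$$
\frac{p_0p}{\bar p}=p_0+(p-\bar p)+\frac{(p_0-\bar p)(p-\bar p)}{\bar p}.
$$
The middle term produces the left side of the theorem. By convexity, $h(\bar p,p_0)\le\epsilon$. Since $P_0\phi_p=0$, the first term contributes at most $2\tau P_0(\bar p=0)\le2\tau\epsilon^2$ in absolute value.

The third term contributes at most $2\tau\int|p_0-\bar p|\rho$, where $\rho=\langle|p-\bar p|\rangle_n/\bar p\le2$ on $\{\bar p>0\}$ and $\rho=0$ elsewhere. The Cauchy–Schwarz inequality gives
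$$
\int\bar p\rho^2\le4\langle h^2(p,\bar p)\rangle_n\le16\epsilon^2 .
$$
Moreover, $|p_0-\bar p|\le(\sqrt{p_0}-\sqrt{\bar p})^2+2\sqrt{\bar p}\,|\sqrt{p_0}-\sqrt{\bar p}|$. Hence $\int|p_0-\bar p|\rho\le2\epsilon^2+8\epsilon^2$, and the total error is at most $22\epsilon^2\tau$. ∎

*Proof of Lemma 2.1.* The integral of $e^{\ell_n}$ over the set in question is at most
$$
e^t\int_BZ\,d\Pi\le ae^t\int Z\,d\Pi=ae^t\int e^{\ell_n}d\Pi .\qquad∎
$$

### 5.2. Inverting the operator

From now on $u=p_G-p_0$ and $\tau_n=b_n^\beta$, so that $n\tau_n^2=b_n^{-1}\log n$. Cells of partitions are intervals $(s,t]$. We write $\|v\|_{BV(I)}$ for the sum of the supremum of $|v|$ and the variation of $v$ on $I$.

**Lemma 5.1.** *There are a differential operator $L=\sum_{j=0}^\beta a_j\partial^j$, with constant coefficients and $a_\beta\ne0$, and functions $q,\tilde q\in L_1\cap L_\infty$ such that*
$$
Lk=\delta_0+q,\qquad Lk+\tilde q*k=\delta_0 .
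$$
*Under (B), $q=\tilde q=0$.*

*Proof.* Under (B), let $L$ have symbol $1/\hat k$. In general, let $1/a_\beta$ be the jump of $k^{(\beta-1)}$, so that $q=Lk-\delta_0$ is a function. The jump of $q^{(i)}$ at zero equals $a_{\beta-1-i}/a_\beta$ plus terms involving only coefficients of higher index. We can therefore choose $a_{\beta-1},\dots,a_0$ successively so that $q,\dots,q^{(\beta-1)}$ are continuous. Then $(1+\partial)^\beta q\in L_1\cap L_\infty$.

The measure $(1+\partial)^\beta k$ is a nonzero multiple of $\delta_0$ plus an integrable function, and its Fourier transform has no zeros. By Wiener's lemma it has a convolution inverse $\mu$ of the same form. Take $\tilde q=-\mu*(1+\partial)^\beta q$. ∎

It follows that, for compactly supported $w$ such that $Lw$ is a finite measure,
$$
Lu=G-G_0-\tilde q*u,\qquad k*(Lw)=w+q*w . \tag{5.1}
$$
The second identity holds everywhere when $w$ is right-continuous. Integrating the first gives
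$$
F_G(x)-F_0(x)=\sum_{j=1}^\beta a_ju^{(j-1)}(x)+\int\varphi_x\,u , \tag{5.2}
$$
where $\varphi_x(y)=a_01\{y\le x\}+\int_{-\infty}^{x-y}\tilde q$ is uniformly bounded.

**Lemma 5.2.** *Let $I$ be a cell of length $b\le1$.*

*(a) If $Lv$ is a finite measure on $I$, then*
$$
\|v\|_{BV(I)}+\sum_{j<\beta}b^j\sup_I|v^{(j)}|\le C\Bigl(b^{-1}\int_I|v|+b^{\beta-1}|Lv|(I)\Bigr).
$$

*(b) For every finite positive measure $H$ on $I$ there is a positive measure $H'$, with the same mass and carried by at most $\beta+1$ points of $I$, such that $H'-H=Lw$. Here $w$ vanishes outside $I$ and $\|w\|_{BV(I)}\le Cb^{\beta-1}H(I)$.*

*Proof.* Let $\Phi$ solve $L\Phi=0$ with $\Phi^{(j)}(0)=0$ for $j<\beta-1$ and $\Phi^{(\beta-1)}(0)=1/a_\beta$. For a signed measure $\sigma$ on $I$, put
$$
v_\sigma(x)=\int_{z\le x}\Phi(x-z)\,d\sigma(z).
$$
Then $Lv_\sigma=\sigma$, and the left side in (a), evaluated at $v_\sigma$, is at most $Cb^{\beta-1}|\sigma|(I)$.

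For (a), take $\sigma=(Lv)|_I$. The difference $v-v_\sigma$ solves the homogeneous equation. After $I$ is rescaled to unit length, the solutions form $\beta$-dimensional spaces that depend continuously on $b\in[0,1]$. All the norms involved are uniformly equivalent on these spaces.

For (b), the functions $z\mapsto\Phi(x-z)$, $x\in\mathbb R$, span a space of dimension at most $\beta$. By Carathéodory's theorem there is an $H'$ as stated that gives them the same integrals as $H$. Then $w=v_{H'-H}$ vanishes on both sides of $I$. ∎

Summing (a) over cells of length of order $s$, we obtain for an interval $J$ with $|J|\ge s$ and for $j<\beta$,
$$
\|v^{(j)}\|_{L_1(J)}\le C\bigl(s^{-j}\|v\|_{L_1(J)}+s^{\beta-j}|Lv|(J)\bigr). \tag{5.3}
$$

Fix a compact interval $W\subset U$ containing $V$ in its interior. Fix open intervals $I_-,I_+\subset U$ on the two sides of $W$, at positive distance from it, and put $\kappa=\min G_0(I_\pm)$.

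**Lemma 5.3.** *(a) If $G(I_\pm)\ge\kappa/8$, then $p_G\ge c$ on $W$, and*
$$
|k^{(j)}(x-z)|\le Cp_G(x)\qquad(z\in W,\ x\ne z,\ j\le\beta+1).
$$

*(b) As $G\to G_0$ weakly, $\|u\|_1\to0$ and $\sup_W|u|\to0$. There is a weak neighbourhood $\mathcal N$ of $G_0$ in which $G(I_\pm)\ge\kappa/2$ and*
$$
Lu=G-g\,dz\ \text{ on }W,\qquad c_0/2\le g\le2/c_0 .
$$

*(c) Let $G\in\mathcal N$ and let $I$ be a cell of length $b\le1$. Suppose that the $b$-neighbourhood of $I$ lies in $W$ and that $|u|\le Mb^\beta$ there. Then, with $C$ depending on $M$,*
$$
G(I)\le Cb,\qquad \|u\|_{BV(I)}\le Cb^\beta,\qquad \sup_I|u^{(j)}|\le Cb^{\beta-j}\quad(j<\beta).
$$

*Proof.* (a) Suppose that $x>z$ and that $k>0$ on $(0,\infty)$. For $z'\in I_-$ we have $|k^{(j)}(x-z)|\le Ck(x-z')$. This follows from compactness if $x-z\le1$, and from K2, which makes $\log k$ Lipschitz, if $x-z>1$. Integrate over $z'\in I_-$. The case $x<z$ is symmetric, and the bound is trivial on a half-line where $k$ vanishes. Positivity of $k$ on at least one half-line gives $p_G\ge c$ on $W$.

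(b) The kernel has bounded variation, so $\|p_G-p_H\|_1\le CW_1(G,H)$. It is the sum of a bounded Lipschitz function and a multiple of $1_{[0,\infty)}$, and $F_0$ is continuous on $U$. This gives the uniform convergence. Finally, take $g=g_0+\tilde q*u$ in (5.1).

(c) Test $Lu=G-g\,dz$ against a smooth cut-off at scale $b$ that equals one on $I$. Integration by parts gives $G(I)\le Cb+Cb^{1-\beta}Mb^\beta$. Hence $|Lu|(I)\le Cb$, and Lemma 5.2(a) applies. ∎

### 5.3. The direct problem

Let $B_0,\dots,B_N$, with $1\le N\le n$, partition $\mathcal Z$ into sets of Lebesgue measure at least $n^{-4}$. If $H\in\mathcal G$ and $H(B_0)\ge1/n$, then
$$
\Pi\bigl(n^{-4}\le G(B_i)-H(B_i)\le2n^{-4},\ i=1,\dots,N\bigr)\ge e^{-CN\log n}. \tag{5.4}
$$
Indeed, this box has volume $n^{-4N}$. On it all coordinates are at least $n^{-4}$, and the Dirichlet parameters lie between $cn^{-4}$ and $\alpha(\mathcal Z)$. The Dirichlet density is therefore at least $n^{-CN}$.

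**Lemma 5.4.** *Let $\epsilon_n=n^{-1/4}(\log n)^2$. The posterior probability of $\{h(p_G,p_0)\le\epsilon_n\}$ tends to one in probability, and both the posterior and $\hat G$ are weakly consistent. Under (A), the posterior contracts in $h$ at the rate $\tau_n$, and $h(p_{\hat G},p_0)=O_P(r_n^\beta)$.*

*Proof.* We use Theorem 2.1 of [11]. It gives contraction in $h$ at a multiple of $\delta_n$, where $n\delta_n^2\to\infty$, under two conditions. The Hellinger entropy of the model at $\delta_n$ must be $O(n\delta_n^2)$. The prior must give mass at least $e^{-Cn\delta_n^2}$ to the densities for which the first two $P_0$-moments of $\log(p_0/p)$ are $O(\delta_n^2)$. If $p_0/p\le R$ with $R\ge e$, these moments are at most $Ch^2(p,p_0)\log^2R$; see [13, Appendix B].

Since $h^2(p_G,p_H)\le CW_1(G,H)$, the Hellinger entropy at $\delta$ is $O(\delta^{-2})$. Apply (5.4) with $H=G_0$ and about $\sqrt n$ equal cells. The resulting $G$ satisfy $h^2(p_G,p_0)\le Cn^{-1/2}$. They give mass at least $n^{-4}$ to both end cells, so $p_0\le Cn^4p_G$ by the argument of Lemma 5.3(a). We can thus take $\delta_n=n^{-1/4}\log n$.

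The densities $p_G$ have uniformly bounded variation and an integrable envelope. Their $L_1$ bracketing numbers are therefore finite, which gives Hellinger consistency of the maximum likelihood estimator [26, Chapter 4]. Weak consistency follows from compactness of $\mathcal G$ and identifiability.

Under (A), all ratios $p_G/p_0$ are bounded above and below. On the 1-neighbourhood of $\mathcal Z$, the functions $p_G$ are bounded and $p_G^{(\beta-1)}$ has uniformly bounded variation. Outside it, $p_G/p_0$ has uniformly bounded derivatives up to order $\beta$, and $p_0$ has exponential tails. The standard entropy bounds for these two classes ([3] and [27, Theorem 2.7.5 and Corollary 2.7.4]) give Hellinger bracketing entropy $O(\delta^{-1/\beta})$. This entropy bound yields the rate $n^{-\beta/(2\beta+1)}$ for the maximum likelihood estimator [26, Chapter 7].

For the prior mass, keep the atoms of $G_0$ that are larger than $b_n$. Split the remaining measure into $O(1/b_n)$ cells of length at most $b_n$ and mass at most $2b_n$, and apply Lemma 5.2(b) in each cell. This gives $H=G_0+Lw\in\mathcal G$ with $O(1/b_n)$ atoms and $|w|\le C\tau_n$. By (5.1), $|p_H/p_0-1|\le C\tau_n$. By (5.4), a $W_1$-ball of radius $n^{-2}$ around $H$ has prior mass at least $e^{-Cb_n^{-1}\log n}=e^{-Cn\tau_n^2}$. So we can take $\delta_n=\tau_n$. ∎

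### 5.4. Local modifications

For an interval $I$, let $\nu_n(I)$ be the supremum of $|(\mathbb P_n-P_0)(I')|$ over intervals $I'\subset I$. Integration by parts and the Dvoretzky–Kiefer–Wolfowitz inequality give
$$
|(\mathbb P_n-P_0)(v1_I)|\le C\nu_n(I)\|v\|_{BV(I)},\qquad \mathrm E_0\nu_n(I)\le C\sqrt{|I|/n}. \tag{5.5}
$$
The nonlocal part of the operator enters through
$$
e_n(G)=\sup_{z\in W}\Bigl|\mathbb P_n\frac{q(\cdot-z)}{p_G}-\int q\Bigr| .
$$
Under (B) this is zero. Under (A), uniformly over $\mathcal G$,
$$
e_n(G)\le C\|u\|_1+O_P(n^{-1/2}). \tag{5.6}
$$
To see this, note that $q(\cdot-z)/p_G$ is uniformly bounded, so its $P_0$-integral differs from $\int q$ by at most $C\|u\|_1$. It has bounded variation near $\mathcal Z$ and a bounded derivative elsewhere. Its integral against $\mathbb P_n-P_0$ is therefore controlled by the supremum and $L_1$ distances between the empirical and true distribution functions. Both are $O_P(n^{-1/2})$.

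**Lemma 5.5.** *Let $G\in\mathcal N$ have positive likelihood, and let $J\subset W$ be partitioned into cells $I$. Let $w$ vanish outside $J$, with $G+Lw$ a finite positive measure and $\sup_J(|u|+|w|)\le\sigma$. If $\sigma$ is small enough, then $G+Lw$ has mass in $[1/2,2]$, and its normalization $G'$ satisfies*
$$
\begin{aligned}
\frac{\ell_n(G')-\ell_n(G)}n\ge{}&\int_J\frac{u^2-(u+w)^2}{2p_0}-C\sum_I\nu_n(I)\|w\|_{BV(I)}\\
&-C\sigma|J|\,e_n(G)-C\sigma^2|J|\bigl(\sigma+|J|+\nu_n(J)\bigr).
\end{aligned}
$$

*Proof.* Put $r=q*w$. By Lemma 5.3(a), $|r|\le C\sigma|J|p_G$. The mass of $G+Lw$ is $1+\int(w+r)$. By (5.1) and the inequality $\log(1+t)\le t$, the left side is at least
$$
\mathbb P_n\log\Bigl(1+\frac{w+r}{p_G}\Bigr)-\int(w+r).
$$
For small $s$ and $t$ we have $\log(1+s+t)\ge\log(1+s)+t-C|st|-Ct^2$. Apply this with $s=w/p_G$ and $t=r/p_G$.

The last two terms contribute at most $C\sigma^2|J|(|J|+\nu_n(J))$. Next, $|\mathbb P_n(r/p_G)-\int r|\le\|w\|_1e_n(G)$. Since $p_G\ge c$ on $W$ and $p_G$ has bounded variation, (5.5) bounds $(\mathbb P_n-P_0)\log(1+w/p_G)$ by the sum over $I$. Finally, Taylor expansion gives
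$$
P_0\log\Bigl(1+\frac w{p_G}\Bigr)-\int w=-\int_J\frac{uw+w^2/2}{p_0}+O(\sigma^3|J|).\qquad∎
$$

A *grid interval* is a cell $J\subset W$ with endpoints in $n^{-1}\mathbb Z$. An *$N$-modification* of $G$ on $J$ is a probability measure that equals $aG$ outside $J$, for some $a\in[1/2,2]$, and whose restriction to $J$ is carried by at most $N$ points.

The next lemma is the main step. It shows that a large error at one point can be removed by a modification with a bounded number of atoms.

**Lemma 5.6.** *After shrinking $\mathcal N$, there are constants $A$ and $N_0$ with the following property. Let $G\in\mathcal N$ have positive likelihood, and let $y\in V$ satisfy $|u(y)|\ge n^{-\beta}$. Then there are $b\ge|u(y)|^{1/\beta}$, a grid interval $J\subset[y-4Ab,y+4Ab]$ with $|J|\ge b$, and an $N_0$-modification $G'$ of $G$ on $J$ such that*
$$
\frac{\ell_n(G')-\ell_n(G)}n\ge cb^{2\beta+1}-Cb^\beta\nu_n(J)-Cb^{\beta+1}e_n(G). \tag{5.7}
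$$

*Proof.* We choose $A\ge3$ in Step 3 and shrink $\mathcal N$ afterwards. By Lemma 5.3(b), this makes $\sup_W|u|$ as small as we need. Constants without a subscript $A$ do not depend on $A$ in Steps 1–3.

*Step 1: the window.* Start at $x=y$ and put $b=|u(x)|^{1/\beta}$. If some point within $2Ab$ of $x$ has $|u|>(2b)^\beta$, move $x$ to that point and update $b$. Each move at least doubles $b$, so the total displacement is at most $2A$ times the current $b$. Since $\sup_W|u|$ is small, the procedure stays in $W$ and stops.

At the end, $|u(x)|=b^\beta$ and $|u|\le(2b)^\beta$ on $[x-2Ab,x+2Ab]$. Let $J$ be the smallest grid interval containing $(x-Ab,x+Ab)$. By Lemma 5.3(c),
$$
|u^{(j)}|\le Cb^{\beta-j}\ \text{ on }J,\qquad G(J)\le C_Ab,\qquad \|u\|_{BV(J)}\le C_Ab^\beta .
$$
Moreover, $|u|\ge b^\beta/2$ on an interval of length $cb\le b$ adjacent to $x$. For $\beta\ge2$ this follows from the bound on $u'$. For $\beta=1$ it follows from $a_1u'=G-g-a_0u\ge-C$, by going right if $a_1u(x)>0$ and left otherwise.

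*Step 2: a positive competitor.* Write $t=(\cdot-x)/(Ab)$ and
$$
\zeta=(1-t^2)_+,\qquad \chi=\zeta^{\beta+2},\qquad \psi=a_\beta^{-1}(t^3-t)^\beta\,1\{|t|\le1\}.
$$
Leibniz's rule gives $L(\chi u)=\chi Lu+R$, where $R$ vanishes for $|t|>1$. For $|t|\le1$, Step 1 and Young's inequality give
$$
|R|\le C\sum_{i=1}^\beta A^{-i}\zeta^{\beta+2-i}\le\frac{c_0}4\chi+C_1A^{-\beta-2}.
$$
The function $\psi$ is $C^{\beta-1}$, so $\Psi=(Ab)^\beta L\psi$ is a bounded function. On $|t|<1$ it equals the $\beta$th derivative of $(t^3-t)^\beta$ up to an error $O(Ab)$. That derivative is $2^\beta\beta!\ge2$ at $t=\pm1$. Hence, for some $\eta>0$ depending only on $\beta$, and for small $Ab$, we have $\Psi\ge1$ on $1-\eta\le|t|<1$.

Put $w_0=-\chi u+C_1A^{-2}b^\beta\psi$. Then
$$
G+Lw_0=(1-\chi)G+\bigl(\chi g-R+C_1A^{-\beta-2}\Psi\bigr)\,dz .
$$
The density in brackets vanishes for $|t|>1$. For $|t|<1$ it is at least
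$$
\frac{c_0}4\chi+C_1A^{-\beta-2}(\Psi-1).
$$
This is nonnegative for $|t|\ge1-\eta$. For $|t|\le1-\eta$ we have $\chi\ge\eta^{\beta+2}$, so it is nonnegative there too when $A$ is large. Thus $G+Lw_0\ge0$.

*Step 3: the gain.* We have $u+w_0=(1-\chi)u+O(A^{-2}b^\beta)$ on $J$. Therefore
$$
\int_J\frac{u^2-(u+w_0)^2}{2p_0}\ge\int_J\frac{\chi u^2}{2p_0}-CA^{-1}b^{2\beta+1}\ge(c_1-CA^{-1})\,b^{2\beta+1},
$$
where the last inequality uses the end of Step 1. Fix $A$ so that Step 2 applies and the right side is at least $\frac34c_1b^{2\beta+1}$.

*Step 4: discretization.* Split $J$ into $m$ equal cells and apply Lemma 5.2(b) to $G+Lw_0$ in each. This measure has mass at most $C_Ab$ on $J$. We obtain $w_1$ such that $G+L(w_0+w_1)$ is positive and is carried on $J$ by at most $(\beta+1)m$ points, with
$$
\|w_1\|_{BV(J)}\le C_Ab^\beta,\qquad \|w_1\|_1\le C_Am^{-\beta}b^{\beta+1}.
$$
Replacing $w_0$ by $w=w_0+w_1$ changes the integral in Step 3 by at most $C_Am^{-\beta}b^{2\beta+1}$. For a large fixed $m$, it remains at least $\frac12c_1b^{2\beta+1}$.

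Apply Lemma 5.5 with the single cell $J$ and $\sigma=C_Ab^\beta$. Its last term is at most $C_Ab^{2\beta+2}+C_Ab^\beta\nu_n(J)$, and $b$ is small. This gives (5.7). ∎

Let $E_n$ be the event on which the following three statements hold:

- the observations are more than $n^{-4}$ apart;
- $\nu_n(I)\le C\sqrt{|I|\log n/n}$ for all intervals $I\subset W$ with $|I|\ge\log n/n$;
- under (A), $e_n(G)\le C\|u\|_1+\tau_n$ for all $G\in\mathcal G$.

Boundedness of $p_0$, Bernstein's inequality with a union bound over a grid, and (5.6) give $P_0(E_n)\to1$.

For a grid interval $J$, let $G_{\rm in}$ and $G_{\rm out}$ be the normalized restrictions of $G$ to $J$ and $J^c$. Under the prior, $G_{\rm in}$, $G_{\rm out}$ and $G(J)$ are independent, and $G_{\rm in}$ is a Dirichlet process with base measure $\alpha|_J$ [13, Chapter 4]. Let $Z_J(G)$ be the prior integral of $e^{\ell_n}$ over $G_{\rm in}$ and $G(J)$, with $G_{\rm out}$ held fixed.

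**Lemma 5.7.** *On $E_n$, for large $n$, every $N$-modification $G'$ of $G\in\mathcal N$ on a grid interval $J$, with $1\le N<n$, satisfies*
$$
\log Z_J(G)\ge\ell_n(G')-CN\log n .
$$

*Proof.* Split $J$ into cells of length $n^{-4}$. Call those containing atoms of $G'$ *occupied*. Partition $\mathcal Z$ into $B_0=J^c$, the occupied cells, and the rest of $J$. By (5.4) and independence, the following set of measures $H$ has conditional prior probability at least $e^{-CN\log n}$ given $H_{\rm out}=G_{\rm out}=G'_{\rm out}$. Each such $H$ gives every occupied cell at least the mass that $G'$ does, and satisfies $H\ge(1-Cn^{-3})G'$ on $J^c$.

Suppose that $x$ lies outside the closures of the occupied cells. By Lemma 5.3(a), $k(x-\cdot)$ oscillates by at most $Cn^{-4}p_{G'}(x)$ on each of them. Hence $p_H(x)\ge(1-Cn^{-3})p_{G'}(x)$.

At most $N$ observations lie in those closures. There $p_H\ge c\ge c'p_{G'}$, again by Lemma 5.3(a). So $\ell_n(H)\ge\ell_n(G')-CN$ on the whole set. ∎

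### 5.5. Proof of Theorem 3.1

Work on $E_n$. By Lemma 5.4 we may restrict attention to $G\in\mathcal N$ with $e_n(G)\le C\tau_n$.

Apply Lemma 2.1 with $\pi=G_{\rm out}$, $a=1$ and $t=-3\log n$ to each of the $O(n^2)$ grid intervals. With posterior probability $1-O(1/n)$,
$$
\ell_n(G)>\log Z_J(G)-3\log n\quad\text{for all grid intervals }J .
$$
For such $G$, Lemma 5.7 shows that every $N_0$-modification satisfies
$$
\ell_n(G')-\ell_n(G)\le C_2\log n . \tag{5.8}
$$

Suppose that $|u(y)|\ge(Mb_n)^\beta$ for some $y\in V$. Lemma 5.6 provides $b\ge Mb_n$ and $G'$ satisfying (5.7). On $E_n$,
$$
b^\beta\nu_n(J)\le CM^{-\beta-1/2}b^{2\beta+1},\qquad b^{\beta+1}e_n(G)\le CM^{-\beta}b^{2\beta+1}.
$$
For large $M$ this gives
$$
\ell_n(G')-\ell_n(G)\ge\tfrac c2\,nb^{2\beta+1}\ge\tfrac c2M^{2\beta+1}\log n,
$$
which contradicts (5.8). Hence $\sup_V|u|\le C\tau_n$ with posterior probability tending to one.

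Since $V$ is arbitrary, the same holds on a larger interval. Lemma 5.3(c) with $b=b_n$ then gives the result for $p^{(j)}$.

For $F$, use (5.2). The last term is $O(\tau_n)$ under (A), and is $O(\epsilon_n)=o(b_n)$ if $\beta\ge2$. The only remaining case is (B) with $\beta=1$, which is the exponential density. The assertion on $W_1=\|F_G-F_0\|_{L_1(\mathcal Z)}$ follows from (5.2), (5.3) with $s=b_n$, and Lemma 5.4. ∎

*The minimax lower bound.* Take a smooth, compactly supported $\omega\ne0$ with $\int\omega=0$. Put $w_i=\eta b_n^\beta\omega((\cdot-x_i)/b_n)$ for about $c/b_n$ points $x_i\in V$ giving disjoint supports in $V$. For small $\eta$, the measures $G_i=G_0+Lw_i$ belong to the class described after Theorem 3.1. By (5.1) and Lemma 5.3(a), the Kullback–Leibler divergence of $p_{G_i}$ from $p_0$ is at most $C\eta^2b_n^{2\beta+1}=C\eta^2\log n/n$. The targets $T_{G_i}$ are $c\eta b_n^d$-separated in the supremum norm on $V$. Fano's inequality gives the bound.

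### 5.6. Proof of Theorem 3.2

Let $\mathcal S_n$ be the set of $G\in\mathcal N$ such that $h(p_G,p_0)\le\epsilon_n$, $\sup_W|u|\le M\tau_n$ and, under (A), $\|u\|_1\le M\tau_n$. By Lemma 5.4 and Theorem 3.1 applied to $W$, its posterior probability tends to one for large $M$.

Choose a grid interval $J\supset V$ whose endpoints stay at a fixed positive distance from $V$ and from $W^c$. Partition it into $O(1/b_n)$ cells $I$ of length of order $b_n$. For $G\in\mathcal S_n$, Lemma 5.3(c) gives
$$
G(I)\le Cb_n,\qquad \|u\|_{BV(I)}\le C\tau_n,\qquad \sup_J|u^{(j)}|\le Cb_n^{\beta-j}. \tag{5.9}
$$

*The posterior has few large atoms.* Work on $E_n$ and let $G\in\mathcal S_n$. Apply Lemma 5.2(b) to $G$ in every cell. This produces an $O(1/b_n)$-modification $G'=G+Lw$ with $\|w\|_{BV(I)}\le C\tau_n$. Lemma 5.5 gives $\ell_n(G')\ge\ell_n(G)-Cn\tau_n^2$. By Lemma 5.7,
$$
\ell_n(G)\le\log Z_J(G)+C_3b_n^{-1}\log n .
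$$

Let $N=\lceil D/b_n\rceil$. Let $B$ be the event that the $N$ largest atoms of $G_{\rm in}$ leave mass more than $1/n$. In the stick-breaking representation, minus the logarithm of the mass left after $N$ steps has the gamma distribution with shape $N$ and rate $\alpha(J)$. Thus
$$
\Pi(B\mid G_{\rm out})\le\frac{(\alpha(J)\log n)^N}{N!}\le e^{-cN\log n}
$$
for large $n$, with $c$ depending only on $\beta$. For large $D$, Lemma 2.1 shows that the posterior probability of $B\cap\mathcal S_n$ tends to zero.

*Proof of (i).* Let $G\in\mathcal S_n\setminus B$. Removing $N$ points from $V$ leaves at most $N+1$ intervals, each of $G$-mass at most $1/n$. Fix one of them, and let $t$ be the Lebesgue measure of the part on which $|T_G-T_0|\le\eta b_n^d$. We claim that
$$
t\le C\eta^{1/d}b_n+C/n . \tag{5.10}
$$

For $T=F$, this holds because $F_G$ varies by at most $1/n$ on the interval, while $F_0$ has slope at least $c_0$.

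For $T=p^{(j)}$ we use the standard sublevel set argument [4]. By (5.9) and Lemma 5.3(b), $a_\beta u^{(\beta)}=G-\tilde g\,dz$ with $\tilde g\ge c_0/4$ for large $n$. If $t>0$, choose $d+1$ points of the sublevel set with consecutive distances at least $t/(2d)$. The divided difference of $u^{(j)}$ at these points is at most $C\eta b_n^dt^{-d}$ in absolute value. It also equals $1/d!$ times the integral, against $u^{(\beta)}$, of a B-spline probability density bounded by $C/t$. Therefore
$$
\frac{c_0}4-\frac C{nt}\le C\eta b_n^dt^{-d},
$$
which gives (5.10).

Summing over the intervals, the sublevel set in $V$ has measure at most $C\eta^{1/\beta}+o(1)$. Part (i) follows by Fubini's theorem.

*Proof of (ii).* Apply Theorem 2.1 with $\mathcal S=\mathcal S_n$ and $\phi_p=1_Ju$. By (5.5) and (5.9),
$$
\mathrm E_0\int_J\langle(p-\bar p)^2\rangle_n
\le C\tau_nb_n^{-1}\sqrt{b_n/n}+C\epsilon_n^2\tau_n
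\le\frac{C\tau_n^2}{\sqrt{\log n}}=Cs_n^{2\beta}.
$$
Let $G,G'$ be independent draws from the posterior conditioned on $\mathcal S_n$, and put $v=p_G-p_{G'}$. Then $\mathrm E\|v\|_{L_1(J)}\le Cs_n^\beta$. By (5.1), $|Lv|(J)\le C$. So (5.3) with $s=s_n$ gives
$$
\mathrm E\|v^{(j)}\|_{L_1(J)}\le Cs_n^{\beta-j},\qquad j<\beta .
$$

To treat $F$, apply Theorem 2.1 again, with $\phi_p=\varphi_x\int\varphi_xu$. Uniformly in $x$, the expected posterior variance of $\int\varphi_xp$ is at most
$$
C\epsilon_nn^{-1/2}+C\epsilon_n^3=o(s_n^2).
$$
With (5.2), this yields $\mathrm E\|T_G-T_{G'}\|_{L_1(V)}\le Cs_n^d$ for every target. Conditioning on $\mathcal S_n$ changes the posterior by $o_P(1)$ in total variation. Markov's inequality now gives (ii).

*Proof of (iii).* Choose $\lambda_n\to\infty$ so slowly that $\Lambda_n\lambda_ns_n^d=o(b_n^d)$. If $C_n(x)$ has length greater than $\lambda_ns_n^d$, then two posterior draws of $T_G(x)$ differ by more than this amount with probability at least $\gamma^2/4$. By (ii), the $P_0$-probability of such a long interval tends to zero on average over $V$.

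If the interval is shorter and its dilation contains $T_0(x)$, then for any fixed $\eta>0$ and large $n$,
$$
\Pi\bigl(|T_G(x)-T_0(x)|\le\eta b_n^d\mid X^n\bigr)\ge1-\gamma .
$$
By (i), the limit superior of the integrated coverage is at most $C\eta^{1/\beta}/(1-\gamma)$. Let $\eta\downarrow0$. ∎

### 5.7. Proof of Theorem 4.1

Take $V$ with $x_0$ in its interior and put $u=p_{\hat G}-p_0$. With probability tending to one, $\hat G\in\mathcal N$. By (5.6) and Lemma 5.4, $e_n(\hat G)=O_P(r_n^\beta)$. Under (B), $e_n$ vanishes and only weak consistency is needed.

By (5.5), the variable
$$
\Xi_n=r_n^{-\beta-1}\sum_{i\ge0}2^{-i}\nu_n\bigl([x_0-2^ir_n,\,x_0+2^ir_n]\bigr)
$$
has bounded expectation. For every $t\ge r_n$ we have $\nu_n([x_0-t,x_0+t])\le2\Xi_nr_n^\beta t$.

Let $y\in V$ satisfy $|u(y)|\ge r_n^\beta$. No modification increases the likelihood of $\hat G$. So (5.7) gives, for some $b\ge|u(y)|^{1/\beta}$,
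$$
b^{\beta+1}\le O_P(1)\,r_n^\beta\,(|y-x_0|+b),
$$
where the $O_P(1)$ factor does not depend on $y$. Consequently, uniformly in $y\in V$,
$$
|u(y)|\le O_P(1)\,r_n^\beta\bigl(1+|y-x_0|/r_n\bigr)^{\beta/(\beta+1)}. \tag{5.11}
$$
Lemma 5.3(c) with $b=r_n$ gives the bounds for the derivatives. Under (A), (5.2) and Lemma 5.4 give the bound for $F$.

Suppose that $\hat G$ has no mass in $(x_0,x_0+t)\subset V$. Testing $Lu=-g$ against a bump in that interval gives $t^\beta\le C\sup_{(x_0,x_0+t)}|u|$. By (5.11), $t=O_P(r_n)$. The left side of $x_0$ is treated in the same way. ∎

## 6. Discussion

In the models considered here, the Dirichlet process posterior estimates as well as possible in the supremum norm, but it understates its own error. The two facts have a common cause. The price of $\log n$ per atom makes the posterior work at the resolution $b_n$, which is the right one for uniform estimation. At a typical point that resolution is too coarse: the approximation error exceeds the noise, and Theorem 2.1 ties the posterior spread to the noise.

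Several cases remain open. We treat integer degrees of ill-posedness in one dimension, at points where the mixing density is positive. Fractional degrees would require a substitute for the differential operator in Lemma 5.6, and supersmooth kernels such as the Gaussian are not covered. The coverage statement is an average over locations. We have not proved it at each fixed point, and we do not know whether the exponent in the bound $s_n$ on the spread is sharp.

Finally, the total mass of the base measure is fixed throughout. Letting it grow with $n$, or giving it a prior, lowers the price of an atom. Our results suggest that this choice determines whether credible intervals are reliable, and it would be useful to know if some choice restores their coverage.
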